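\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}} \def\A{\mathbb{A}}
\def\cS{\mathcal{S}} \def\cW{\mathcal{W}} \def\cA{\mathcal{A}} \def\cO{\mathcal{O}}
\def\GL{{\rm GL}} \def\SO{{\rm SO}} \def\Aut{{\rm Aut}} \def\Gal{{\rm Gal}}
\def\Ind{{\rm Ind}} \def\aInd{{}^{\rm a}{\rm Ind}} \def\Res{{\rm Res}}
\def\Eis{{\rm Eis}} \def\As{{\rm As}} \def\Hom{{\rm Hom}}
\newcommand{\cj}[1]{{}^\sigma\!#1}

\title[\bf Asai and tensor product $L$-values]{Eisenstein cohomology for ${\rm GL}_N$ and critical values of Asai and tensor product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67; 11F41, 11F70, 11F75, 11F80}

\begin{document}
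\maketitle
\tableofcontents

\section{\bf Introduction}

This article determines, up to algebraic factors, the non-central critical values of the Asai $L$-function of a Hilbert modular form of generic weight over a totally real field of arbitrary degree. These $L$-functions are the essential factors in the zeta function of a Hilbert modular variety with coefficients, and the result covers the other quaternionic Shimura varieties as well. The same method gives Blasius's conjecture, in its exact Galois-equivariant form, for the non-central critical values of a tensor product of any number of elliptic newforms of generic weights and arbitrary levels. None of these $L$-functions is assumed to be automorphic.

\medskip

Let us call a family $(\kappa_i)_{i\in J}$ of positive integers {\it generic} if
\begin{equation}\label{eqn:generic}
\Big|\sum_{i\in J}\epsilon_i\kappa_i\Big|\ \geq\
\begin{cases}3 & \text{for all nonzero } \epsilon\in\{0,\pm1\}^J,\\
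4 & \text{for all } \epsilon\in\{\pm1\}^J.\end{cases}
\end{equation}
This excludes finitely many affine hyperplanes. For $i\in J$ put
\begin{equation}\label{eqn:e}
e(i,J)\ =\ \tfrac12\,\#\Big\{\epsilon\in\{\pm1\}^{J\setminus\{i\}}\ :\ \Big|\sum_{j\neq i}\epsilon_j\kappa_j\Big|<\kappa_i\Big\}.
\end{equation}
Now take a totally real field $F$ of degree $d\geq2$, with set of real embeddings $\Sigma$, and a Hilbert newform $f$ of weight $(k_\tau)_{\tau\in\Sigma}$. The Asai $L$-function of $f$ is the Euler product of degree $2^d$ over $\Q$ attached to the tensor induction of its Galois representation. We normalize it to have centre $1/2$, and we write $a\sim b$ when $a/b\in\bar\Q^\times$. If $(k_\tau-1)_{\tau \in \Sigma}$ is generic, then Thm.\,\ref{thm:asai} gives, at every critical point $s\neq1/2$,
$$
L^u(s,\As(f))\ \sim\ \pi^{2^{d-1}s}\prod_{\tau\in\Sigma}Q_\tau(f)^{e(\tau,\Sigma)},
$$
where the $Q_\tau(f)$ are Shimura's quadratic periods; see \S\,\ref{sec:Q}. This is the formula predicted by Deligne's conjecture \cite{De}; the motivic periods in question were studied by Yoshida \cite{Yo94}. Results of this kind come from integral representations when $d=2$ (Shimura \cite{Sh83}, Im \cite{Im}) and $d=3$ (Garrett--Harris \cite{GaH}). We know of no earlier result for a general $f$ when $d\geq4$.

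\medskip

If $F$ is replaced by $\Q\times\dots\times\Q$, one obtains the tensor product $L$-function of $r$ elliptic newforms, for which Blasius \cite{Bl87} made Deligne's conjecture explicit. The case $r=2$ is due to Shimura \cite{Sh76}. For general $r$ the strongest result so far is that of Chen \cite[Thm.\,B]{Ch}. He assumes \eqref{eqn:generic} with $6$ in place of $4$, and for $r\geq5$ he needs all but two of the forms to have level one. In Thm.\,\ref{thm:blasius} we prove the conjecture at all non-central critical points under \eqref{eqn:generic} alone.

\medskip

The first step is a statement about cross ratios
$$
\frac{L(m,X\times Y)\,L(m,X'\times Y')}{L(m,X\times Y')\,L(m,X'\times Y)}
$$
of Rankin--Selberg $L$-values over a totally real field, where $X_\infty=X'_\infty$ and $Y_\infty=Y'_\infty$; see Thm.\,\ref{thm:cross}. Such cross ratios, and their use for comparing a modular form with a CM form of the same weight, were introduced by Chen \cite{Ch} over $\Q$, and we follow his strategy. The $L$-value occurs in the Whittaker coefficient of an Eisenstein series. The rationality of the corresponding cohomology class is read off from its constant term, as in Harder--Raghuram \cite{HR}. The class is then paired with an auxiliary cusp form, as in Mahnkopf \cite{Ma}, Grobner--Harris \cite{GrH} and Grobner--Lin \cite{GL}. We always include a character in the Eisenstein datum, which lets us construct the auxiliary cusp form by automorphic induction.

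\medskip

Having this over all totally real fields allows us to use potential automorphy \cite{PT} together with Brauer's theorem. (For other applications of this combination to critical values see Virdol \cite{Vi} and Barrera Salazar--Guerberoff \cite{BG}.) It has two consequences. Cross ratios are algebraic for compatible systems that are not known to be automorphic (Prop.\,\ref{prop:cross-galois}). Moreover, a totally real base extension, solvable or not, raises a critical value to the power of the degree, up to $\bar\Q^\times$ (Prop.\,\ref{prop:artin}). The second fact is what makes Asai $L$-functions accessible. Over a large enough field a tensor induction becomes a tensor product, and its factors can then be exchanged for CM forms one at a time.

\medskip

Our results have three limitations. Non-generic weights, parallel weights in particular, are excluded. The central point is not treated, because the factors in Brauer's formula may vanish there; in the cases covered by \cite{Ch} it is known. Finally, in the Asai case we extract a root, and so we do not determine the number field containing the algebraic part.

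\medskip

The two main theorems are thus:
\begin{itemize}
\item Algebraicity of Asai $L$-values in every degree. See Thm.\,\ref{thm:asai}.
\item Blasius's conjecture away from the centre, for generic weights. See Thm.\,\ref{thm:blasius}.
\end{itemize}
They rest on:
\begin{itemize}
\item A cross-ratio theorem over totally real fields. See Thm.\,\ref{thm:cross}.
\item The behaviour of critical values under totally real Artin twists. See Prop.\,\ref{prop:artin}.
\item The behaviour of quadratic periods under non-solvable base change. See Lem.\,\ref{lem:q}.
\end{itemize}

\section{\bf Cohomology of arithmetic groups}

In Sections 2--4, $F$ is a totally real field of degree $d$ with ad\`ele ring $\A$ and Galois closure $\tilde F\subset\C$, and $\sigma$ is an element of $\Aut(\C/\tilde F)$.

\subsection{The locally symmetric spaces}\label{sec:spaces}
Put $G_n=\GL_n/F$, $K_n=\SO(n)^d\cdot\R_{>0}$ and $\cS_n=G_n(F)\backslash G_n(\A)/K_n$. By the cohomology of $\cS_n$ we mean the direct limit over all level structures. An irreducible algebraic representation $V$ of $\Res_{F/\Q}G_n$ has a model over $\tilde F$. Hence $\sigma$ acts semilinearly on $H^\bullet(\cS_n,V)$, on $H_c^\bullet(\cS_n,V)$ and on the cohomology of the Borel--Serre boundary strata. This action commutes with $G_n(\A_f)$ and with $\pi_0:=\pi_0(F_\infty^\times)$.

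For a representation $\Pi_\infty$ of $G_n(F_\infty)$ we abbreviate $H^q(\mathfrak g_n,K_n;\Pi_\infty\otimes V)$ to $H^q(\Pi_\infty)$, where $V$ is dictated by the infinitesimal character. Let $b_n=d\lfloor n^2/4\rfloor$. If $\Pi_\infty$ is irreducible, generic and cohomological, then $H^q(\Pi_\infty)=0$ for $q<b_n$. The space $H^{b_n}(\Pi_\infty)$ is a line if $n$ is odd, and contains each character of $\pi_0$ exactly once if $n$ is even. See \cite[Lem.\,3.14]{Cl} and \cite[\S\,1.1]{JLS}.

\subsection{Weights and exponents}
A cuspidal representation $\pi$ of $G_n(\A)$ will be called {\it regular of weight $w$} if, at each real place, its Langlands parameter restricts to $\C^\times$ as a sum of distinct characters $z^{-p}\bar z^{-q}$ with $p,q\in\Z$ and $p+q=w$. The numbers $(p-q)/2\in w/2+\Z$ are the {\it exponents} of $\pi$ at that place. They are stable under $x\mapsto-x$. The representation $\pi^u=\pi|\det|^{w/2}$ is unitary, and $\pi|\det|^{(n-1)/2}$ is cohomological.

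We use only two kinds of regular $\pi$: those of even rank, and characters $\chi|\cdot|^j$ with $j\in\Z$ and $\chi$ totally even of finite order. For both kinds, $\pi_\infty$ is determined by the weight and the exponents. By Clozel \cite[Thm.\,3.13]{Cl} there is a cuspidal $\cj\pi$ with $\cj\pi_\infty=\pi_\infty$ whose Satake parameters are the $\sigma$-conjugates of those of $\pi$, and $\pi$ has only finitely many conjugates.

\subsection{Whittaker models and cuspidal classes}\label{sec:whittaker}
Let $\psi$ be the standard character of $F\backslash\A$, and define $u\in\hat\Z^\times$ by $\sigma(\psi(x))=\psi(ux)$ for $x\in\A_f$. Haar measures at the finite places are taken to be rational valued. The archimedean measure is then chosen so that $F\backslash\A$ has volume one.

Call a diagonal matrix $t\in\GL_n(\hat\Z)$ {\it adapted} if each entry is $u^{-1}$ times the next one. Let $\Pi$ be cuspidal and cohomological, with Whittaker model $\cW(\Pi)$ for $\psi$ or for $\psi^{-1}$. For adapted $t$, the formula $\cj W(g)=\sigma(W(tg))$ defines a $\sigma$-linear equivariant isomorphism $\cW(\Pi_f)\to\cW(\cj\Pi_f)$.

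Fix a nonzero $\pi_0$-eigenvector $\xi\in H^{b_n}(\cW(\Pi_\infty))$, and use it for both $\Pi$ and $\cj\Pi$. For $W\in\cW(\Pi_f)$, the Fourier expansion turns $\xi\otimes W$ into a class $[\Pi](W)\in H^{b_n}(\cS_n,V)$. The generalized Hecke eigenspace of $\Pi$ in $H^\bullet(\cS_n,V)$ consists of cuspidal classes, and the corresponding eigenspace in $H^\bullet_c(\cS_n,V)$ maps isomorphically onto it \cite[Chs.\,4 and 5]{HR}. By multiplicity one and Schur's lemma there is $a(\Pi)\in\C^\times$, depending also on $\sigma$, $t$ and $\xi$, such that
\begin{equation}\label{eqn:a}
\sigma\big([\Pi](W)\big)\ =\ a(\Pi)\,[\cj\Pi](\cj W)\qquad\text{for all } W.
\end{equation}

\section{\bf Eisenstein cohomology}

\subsection{Admissible data and the representation at infinity}
An {\it admissible datum} is a sequence $D=(\pi_1,\dots,\pi_\nu)$ of regular cuspidal representations, of ranks $n_i$ and weights $w_1\leq\dots\leq w_\nu$, with the following two properties. First, $n_i$ is even for $i<\nu$ and $n_\nu=1$. Second, at every real place,
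\begin{equation}\label{eqn:admissible}
|x-x'|\ >\ |w_i-w_j|/2
\end{equation}
whenever $x$ is an exponent of $\pi_i$, $x'$ is an exponent of $\pi_j$, and $i\neq j$.

The total rank $N=\sum n_i$ is odd. Let $P=MU$ be the standard parabolic subgroup of $G_N$ of type $(n_1,\dots,n_\nu)$. Denoting unnormalized induction by $\aInd$, we put
$$
I(D)=\Ind_P^{G_N}(\pi_1\otimes\dots\otimes\pi_\nu)=\aInd_P^{G_N}(\Pi_1\otimes\dots\otimes\Pi_\nu),
$$
where $\Pi_i=\pi_i|\det|^{(\sum_{j>i}n_j-\sum_{j<i}n_j)/2}$. Each $\Pi_i$ is cohomological, and we realize it in its $\psi^{-1}$-Whittaker model. Let $\varepsilon$ be the character by which $\pi_0$ acts on $H^0(\Pi_{\nu,\infty})$.

\begin{lemma}\label{lem:infinity}
The representation $I(D)_\infty$ is irreducible, generic and cohomological. Delorme's lemma gives an isomorphism
$$
H^{b_N}(I(D)_\infty)\ \cong\ \bigotimes_i H^{b_{n_i}}(\Pi_{i,\infty})^\varepsilon .
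$$
\end{lemma}

\begin{proof}
A standard module of $\GL_N(\R)$ is irreducible and generic if its adjoint $L$-factor is finite at $s=1$. The factors of $L(s,\pi_{i,\infty}\times\pi_{i,\infty}^\vee)$ are finite there by temperedness. For $i\neq j$ the factors are $\Gamma_\C(s+(w_j-w_i)/2+|x-x'|)$, and these are finite by \eqref{eqn:admissible}.

At a real place, the infinitesimal character consists of the integers $x-w_i/2$. By \eqref{eqn:admissible} they are distinct and ordered in the same way as the exponents $x$. This determines the coefficient system $V$. It also determines the Kostant representative ${\sf w}$ for which $\otimes_i\Pi_{i,\infty}$ has cohomology with coefficients in the summand $V_{\sf w}$ of $H^\bullet(\mathfrak u,V)$. The length of ${\sf w}$ counts, over all real places, the pairs $(x,x')$ from blocks $i<j$ that stand in a prescribed order. The symmetry $(x,x')\mapsto(-x,-x')$ shows that exactly half of the pairs do. Therefore
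$$
l({\sf w})+\sum_i b_{n_i}\ =\ \frac d2\sum_{i<j}n_in_j+\sum_ib_{n_i}\ =\ b_N,
$$
and the assertion follows from \cite[Thm.\,III.3.3]{BW}.
\end{proof}

We identify $V_{\sf w}$ over $\tilde F$ with the tensor product of the coefficient systems of the $\Pi_i$. We choose the vectors $\xi_i$ of \S\,\ref{sec:whittaker} with eigencharacter $\varepsilon$, and we let $\xi_D\in H^{b_N}(I(D)_\infty)$ correspond to $\otimes_i\xi_i$.

\subsection{The Galois action on Eisenstein classes}
The $\pi_i$ have disjoint exponents, so no two of them are twists of each other by a power of $|\det|$. Consequently the rank-one intertwining operators, and with them the Eisenstein series, are holomorphic at $D$, which lies in the closed positive chamber \cite[IV.3]{MW}. For $\phi\in I(D)_f$ let $\Eis_D(\phi)\in H^{b_N}(\cS_N,V)$ be the class of the Eisenstein series attached to $\xi_D\otimes\phi$. Given adapted matrices $t_i\in\GL_{n_i}(\hat\Z)$, we define $\cj\phi\in I(\cj D)_f$ by applying the maps of \S\,\ref{sec:whittaker} to the values of $\phi$.

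\begin{prop}\label{prop:eis}
We have $\ \sigma\big(\Eis_D(\phi)\big)=\prod_i a(\Pi_i)\cdot\Eis_{\cj D}(\cj\phi)$.
\end{prop}

\begin{proof}
By Franke \cite[Thm.\,18]{Fr}, $H^\bullet(\cS_N,V)$ is computed by automorphic forms, and the space of these decomposes according to cuspidal support \cite[Thms.\,1.4 and 2.3]{FS}. By Jacquet--Shalika \cite[Thm.\,4.4]{JS}, the unramified Hecke eigenvalues determine the cuspidal support. Hence the generalized eigenspace with the eigenvalues of $I(D)$ is the cohomology of the space $\cA_D$ spanned by the Taylor coefficients of our Eisenstein series at $D$.

Let $\mathfrak a$ be the real Lie algebra of the $\Q$-split centre of $M$ modulo that of $G_N$. Taking Taylor coefficients gives a surjection
$$
\aInd_P^{G_N}\big(\otimes_i\Pi_i\otimes\C[\mathfrak a]\big)\ \longrightarrow\ \cA_D .
$$
It is also injective. Indeed, the constant term along $P$ returns the given section plus terms that belong to nontrivial permutations of $D$, and these have different Hecke eigenvalues on $M$. Now $H^\bullet(\mathfrak a,\C[\mathfrak a])$ consists of the constants in degree zero. So Delorme's lemma and the degree count in Lem.\,\ref{lem:infinity} show that, in degree $b_N$, the generalized eigenspace is exactly $\Eis_D(I(D)_f)$. The same holds for $\cj D$. In particular $\sigma(\Eis_D(\phi))=\Eis_{\cj D}(\phi')$ for some $\phi'$.

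To identify $\phi'$, restrict to the boundary stratum of $P$. Over $\tilde F$, its cohomology is a sum, over the Kostant representatives, of representations algebraically induced from the cohomology of $M$, and restriction is computed by the constant term \cite[Ch.\,4]{HR}. Project to the summand of ${\sf w}$ and to the eigenspace of $\otimes_i\Pi_i$ in the cohomology of $M$. This sends $\Eis_D(\phi)$ to the function $g\mapsto(\otimes_i[\Pi_i])(\phi(g))$, which determines $\phi$. The map $\sigma$ intertwines this projection with its analogue for $\cj D$. Now \eqref{eqn:a} gives $\phi'=\prod_ia(\Pi_i)\cdot\cj\phi$.
\end{proof}

\subsection{Pairing with a cuspidal class on $\GL_{N+1}$}

\subsubsection{\bf The pairing}
Let $\Psi$ be a regular cuspidal representation of $G_{N+1}(\A)$ of weight $w_\Psi$. Put $s_i=-(w_\Psi+w_i)/2$, so that
$$
L(0,\Psi\times\pi_i)=L(s_i,\Psi^u\times\pi_i^u).
$$
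We say that $\Psi$ {\it separates} $D$ if, at every real place, the exponents of $D$ interlace those of $\Psi$, and $|z-x|\geq s_i>0$ for all exponents $z$ of $\Psi$ and $x$ of $\pi_i$. Assume this.

Let $V'$ be the coefficient system of $\Psi'=\Psi|\det|^{-1/2}$. The numbers $x+s_i-\frac12$ still interlace the $z$. This says that the infinitesimal character of $V^\vee$ interlaces that of $V'$. By the classical branching law there is a nonzero $G_N$-invariant functional on $V'\otimes V$, which we take over $\tilde F$. The space $G_N(F)\backslash G_N(\A)/\SO(N)^d$ has dimension $b_N+b_{N+1}$ and maps properly to $\cS_{N+1}$ at every finite level. Cup product and integration over this space give a $\sigma$-equivariant pairing
$$
\langle\ ,\ \rangle:\ H_c^{b_{N+1}}(\cS_{N+1},V')\times H^{b_N}(\cS_N,V)\ \longrightarrow\ \C .
$$

Let $S$ be a finite set of places containing the archimedean ones and those where $\psi$, $\Psi$ or $D$ ramifies. Take $W\in\cW(\Psi'_f)$, in the $\psi$-Whittaker model, and $\phi\in I(D)_f$ to be pure tensors that are the normalized spherical vectors outside $S$. Cusp forms decrease rapidly, so the pairing of the two classes is a Rankin--Selberg integral for $\GL_{N+1}\times\GL_N$. This unfolds in the usual way; see \cite{Ma}, \cite{GrH}. With Shahidi's formula \cite[Ch.\,7]{Sha} for the Whittaker coefficient of an Eisenstein series, we obtain
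\begin{equation}\label{eqn:unfold}
\big\langle[\Psi'](W),\Eis_D(\phi)\big\rangle\ =\ Z_\infty(D)\,Z_S(W,\phi)\,
\frac{\prod_iL^S(0,\Psi\times\pi_i)}{\prod_{i<j}L^S(1,\pi_i\times\pi_j^\vee)}.
\end{equation}
Here $Z_S$ is the product, over the finite places in $S$, of the local zeta integrals of $W_v$ against the Jacquet integral $J\phi_v$. The number $Z_\infty(D)$ is the archimedean modular symbol evaluated on $\xi_{\Psi'}$ and $J\xi_D$. The denominator is finite and nonzero by \cite{JS} and \cite{Sha}, since in the unitary normalization its arguments are at least $1$.

\subsubsection{\bf The factor at infinity}
As $s_i>0$, the factor $L(0,\Psi_\infty\times I(D)_\infty)$ is finite. The archimedean modular symbol for $\GL_{N+1}\times\GL_N$ is nonzero on the bottom-degree cohomology of any two irreducible generic cohomological representations whose coefficient systems admit an invariant functional. This is a theorem of Jin, Liu and Sun \cite[Thm.\,1.6(b)]{JLS}, which extends results of Sun and of Chen. We may therefore choose the eigenvector $\xi_{\Psi'}$, depending only on $\Psi_\infty$ and $I(D)_\infty$, so that $Z_\infty(D)\neq0$. Note that $Z_\infty(\cj D)=Z_\infty(D)$.

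\begin{lemma}\label{lem:separate}
Let $D=(D',D'')$ run through admissible data cut into two consecutive parts, the total archimedean parameter of each part being fixed. Then
$$Z_\infty(D)\in\tilde F^\times\cdot z'(D')\,z''(D'')$$
for certain nonzero numbers $z'(D')$ and $z''(D'')$.
\end{lemma}

\begin{proof}
By induction in stages, $I(D)_\infty=\aInd(I'\otimes I'')$. Here $I'$ and $I''$ are irreducible, generic and cohomological, by the argument of Lem.\,\ref{lem:infinity}, and their isomorphism classes are fixed. Jacquet integrals can be computed in stages. So can Delorme's isomorphism, up to a factor in $\tilde F^\times$ coming from the identification of the Kostant summands. Thus, up to $\tilde F^\times$, the number $Z_\infty(D)$ is the value of a fixed bilinear form at $(J\xi_{D'},J\xi_{D''})$. Its two arguments lie in the $\varepsilon$-eigenspaces of the bottom-degree cohomology of $\cW(I')$ and $\cW(I'')$. These are fixed lines by \S\,\ref{sec:spaces}.
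\end{proof}

\subsubsection{\bf The basic identity}
Let $\ell$ be a nonzero number attached to some automorphic data, and let $\ell^\sigma$ be the number attached to the $\sigma$-conjugate data. If $\ell^\sigma\neq0$, we put $\partial\ell=\sigma(\ell)/\ell^\sigma$.

\begin{prop}\label{prop:identity}
Suppose that $\Psi$ separates $D$ and that $L^S(0,\Psi\times\pi_i)\neq0$ for all $i$. Then the same values for the conjugate data are nonzero, and
$$
\prod_{i<j}\partial L^S(1,\pi_i\times\pi_j^\vee)\ =\ \frac{\partial Z_\infty(D)}{a(\Psi')}\ \prod_i\frac{\partial L^S(0,\Psi\times\pi_i)}{a(\Pi_i)} .
$$
The adapted matrix used for $a(\Pi_i)$ depends only on $\sigma$, $N$ and the position of the $i$-th block.
\end{prop}

\begin{proof}
Let $t={\rm diag}(u^{-N},\dots,u^{-1})$, and use ${\rm diag}(t,1)$ as the adapted matrix for $\Psi'$. At a finite place the Jacquet integral is
$$
J\phi(g)=\int_{U'}\phi(w_0yg)(1)\,\psi(y)\,dy ,
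$$
where $w_0$ is the permutation matrix reversing the order of the blocks and $U'$ is the unipotent radical of type $(n_\nu,\dots,n_1)$. The integral may be taken over a large compact open subgroup, so it is a finite sum. Let the $t_i$ be the diagonal blocks of $w_0tw_0^{-1}$; they are adapted. The substitution $y\mapsto tyt^{-1}$ gives $J(\cj\phi)(g)=\sigma(J\phi(tg))$.

At the finite places of $S$ choose $\phi_v$ with $J\phi_v(1)\neq0$. By the theory of the Kirillov model, we can choose $W_v$ with $W_v(1)=1$ whose restriction to $G_N(F_v)$ is supported, modulo the upper unipotent group, on a small compact open subgroup fixing both $\phi_v$ and this restriction. Then $Z_S(W,\phi)$ is a nonzero finite sum, and the substitution $g\mapsto tg$ gives $Z_S(\cj W,\cj\phi)=\sigma(Z_S(W,\phi))$. The spherical vectors outside $S$ are carried to spherical vectors. It remains to apply $\sigma$ to \eqref{eqn:unfold} and to use \eqref{eqn:a} and Prop.\,\ref{prop:eis}.
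\end{proof}

\section{\bf Cross ratios of Rankin--Selberg $L$-values}

\subsection{The statement}
An isobaric sum $X$ of regular cuspidal representations of even ranks and of a common weight $w_X$ will be called {\it spaced} if, at every real place, its exponents (counted with multiplicity) are pairwise at least $3$ apart. Two such sums have {\it the same type} if they have the same weight and the same exponents at each real place. They need not decompose in the same way. Minima of exponents are always taken over all real places.

\begin{thm}\label{thm:cross}
Let $X$ and $X'$ be spaced and of the same type.
\begin{enumerate}
\item Let $Y$ and $Y'$ be spaced and of the same type. Suppose that $\delta=\min|x-y|\geq2$, where $x$ and $y$ are exponents of $X$ and $Y$ at the same place. Let $m$ be an integer with $1\leq m-(w_X+w_Y)/2\leq\delta$. Then
$$
R\ =\ \frac{L^S(m,X\times Y)\,L^S(m,X'\times Y')}{L^S(m,X\times Y')\,L^S(m,X'\times Y)}
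$$
satisfies $\partial R=1$ for all $\sigma\in\Aut(\C/\tilde F)$. In particular $R\sim1$.
\item Suppose that $\delta=\min|x|\geq2$. Let $\chi$ be a totally even character of finite order, and let $m$ be an integer with $1\leq m-w_X/2\leq\delta$. Then
$$
\frac{L^S(m,X\otimes\chi)}{L^S(m,X)}\ \sim\ \frac{L^S(m,X'\otimes\chi)}{L^S(m,X')}.
$$
\end{enumerate}
\end{thm}

The points $m$ are the critical points to the right of the centre. All the $L$-values are finite and nonzero there \cite{JS}, \cite{Sha}. The finite Euler factors at $m$ are finite, nonzero and $\sigma$-equivariant \cite[Prop.\,3.17]{Ra}, so $S$ may be changed at will.

\subsection{Proof of Thm.\,\ref{thm:cross}}
We treat (2) as the cross ratio with $Y=\chi$ and $Y'=1$. Equivariance implies algebraicity, because the data have finitely many conjugates.

\subsubsection{\bf Reduction to the first critical point}
We use the theorem of Harder and Raghuram \cite[Thm.\,7.21]{HR}. Let $\pi$ and $\pi'$ be regular cuspidal representations with disjoint exponents, with $\pi$ of even rank. Consider the ratio of the completed $L$-function of $\pi\times\pi'$ at two successive critical points. If $\pi'$ has even rank, this ratio is algebraic and Galois equivariant. If $\pi'$ is a character of finite order, the ratio is an algebraic multiple of a number depending only on $\pi$, the point, and the signature of $\pi'$.

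Apply this to all pairs of cuspidal constituents. The archimedean factors cancel in the cross ratio. Hence it suffices to prove $\partial R=1$ for the smallest $m$, whose unitary normalization is $1$ or $3/2$.

\subsubsection{\bf The Eisenstein datum}
In (1), if $w_X\not\equiv w_Y\pmod 2$, we may assume by symmetry that $w_X$ is even. Choose $w_\Psi$ and numbers $s_X,s_Y,s_\omega$ from the following table.
$$
\begin{array}{l|c|ccc}
 & w_\Psi & s_X & s_Y & s_\omega\\ \hline
(1)\ \ w_X,\ w_Y \text{ even} & 0 & 1 & 1 & 1\\
(1)\ \ w_X,\ w_Y \text{ odd} & 1 & 1 & 1 & 1/2\\
(1)\ \ w_X \text{ even},\ w_Y \text{ odd} & 1 & 3/2 & 1 & 1/2\\
(2)\ \ w_X \text{ even} & 0 & 1 & & 1\\
(2)\ \ w_X \text{ odd} & 0 & 3/2 & & 1
\end{array}
$$
Let $D'$ be the list of constituents of $X$. In (1), let $D''$ be the list of constituents of $Y^\vee$ followed by the character $\omega=1$. In (2), let $D''$ consist of $\omega=Y^{-1}$ alone. Twist each entry by the integral power of $|\det|$ that makes its number $s_i$ equal to $s_X$, $s_Y$ or $s_\omega$ respectively. The parities in the table permit this.

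Put $D=(D',D'')$, and write $s(x)=s_i$ if $x$ is an exponent of the $i$-th entry. Any two exponents of $D$ at the same place satisfy
\begin{equation}\label{eqn:room}
|x-x'|\ \geq\ s(x)+s(x').
\end{equation}
Inside $X$, or inside $Y$, this holds because these are spaced. Between $X$ and $Y$ the distance is at least $2$, and at least $5/2$ if it is not an integer. In (1) we must also compare with the exponent $0$ of $\omega$. The exponents of a spaced sum have absolute value at least $3/2$, and at least $2$ if they are integers, and this suffices in each of the three rows. Since $|w_i-w_j|/2=|s_i-s_j|$ and the $s_i$ are non-increasing, $D$ is admissible.

\subsubsection{\bf The auxiliary cusp form}
Let $h=(N+1)/2$. At each real place consider the $h$ positive numbers $z=x+s(x)$, where $x$ runs through the non-negative exponents of $D$. They lie in $w_\Psi/2+\Z$. By \eqref{eqn:room}, any regular cuspidal $\Psi$ of weight $w_\Psi$ with exponents $\pm z$ separates $D$.

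To construct one, take a totally real cyclic extension $F_1/F$ of degree $h$ and an imaginary quadratic field $K$. Since $F_1K$ is a CM field, it has an algebraic Hecke character $\eta$ of weight $w_\Psi$ whose exponents at the $h$ places above each real place of $F$ are the numbers $z$. Let $\Psi$ be its automorphic induction, first to $F_1$ and then to $F$ \cite{AC}. It is cuspidal because the $\pm z$ are distinct.

If $s_i\geq1$, then $L^S(0,\Psi\times\pi_i)\neq0$ automatically. The only other value that can occur is $L^S(\frac12,\eta^u)$, when $s_\omega=1/2$. By Rohrlich \cite{Ro}, a Hecke $L$-function of a number field has a twist of finite order that is nonzero at any prescribed point. We replace $\eta$ by such a twist. The same $\Psi$ then serves for all four pairs in the cross ratio.

\subsubsection{\bf Conclusion of the proof}
Apply Prop.\,\ref{prop:identity}. On the left side, the terms pairing a constituent of $X$ with one of $Y^\vee$ multiply to $\partial L^S(m,X\times Y)$. Indeed, their argument in the unitary normalization is $1+s_X-s_Y$ in (1) and $1+s_X-s_\omega$ in (2). By Lem.\,\ref{lem:separate}, $\partial Z_\infty(D)$ is a function of $X$ times a function of $Y$. Every other term on either side depends on at most one of $X$ and $Y$. Thus
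$$
\partial L^S(m,X\times Y)=\alpha(X)\,\beta(Y),
$$
with the same functions $\alpha$ and $\beta$ for all four pairs. Hence $\partial R=1$. \qed

\section{\bf Compatible systems and descent}

\subsection{An interlude on CM periods}
For a pure object of weight $w$ we write $L^u(s,\cdot)=L(s+w/2,\cdot)$. Fix an imaginary quadratic field $K\subset\C$. For a totally real field $F$, each real place $v$ extends to an embedding $\varphi_v$ of $FK$ that is the identity on $K$. An algebraic Hecke character $\eta$ of $FK$ then has a vector of exponents $y=(y_v)_v$, and the conjugate character $\eta^c$ has exponents $-y$. Put
$$
P_v(y)=\pi^{y_v}\,p_{FK}\Big(\sum_{v'}2y_{v'}\varphi_{v'},\ \varphi_v\Big)\ \in\ \C^\times/\bar\Q^\times,
$$
where $p_{FK}$ is Shimura's period symbol. By \cite[Thm.\,32.5]{Sh98}, we have $P_v(y+y')\sim P_v(y)P_v(y')$, and $P_v(y)$ is unchanged if $F$ is enlarged, $y$ is pulled back, and $v$ is replaced by a place above it. If $1\leq s\leq|y_v|$ and $s\equiv y_v\pmod \Z$ for all $v$, then \cite[Thm.\,32.12]{Sh98} gives
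\begin{equation}\label{eqn:cm}
L^u(s,\eta)\ \sim\ \pi^{s[F:\Q]}\prod_vP_v(y)^{{\rm sgn}(y_v)}.
\end{equation}
We shall use repeatedly that $\C^\times/\bar\Q^\times$ is torsion free.

\subsection{Potential automorphy}
Let $F_0$ be totally real. A {\it good system} over $F_0$ is a weakly compatible system of even rank, with coefficient field embedded in $\C$, which is pure, regular and totally odd polarized in the sense of \cite{PT}. The last condition asks for a symplectic form with totally odd multiplier or a symmetric form with totally even multiplier. The exponents of a good system of weight $w$ are its Hodge--Tate numbers minus $w/2$, and the words ``spaced'' and ``type'' have the same meaning as before.

The system of a Hilbert newform of weights at least $2$ is good, and it stays good over totally real extensions. A tensor product of good systems is good if it is regular. By \cite[Cor.\,2.2]{PT}, a good system is strictly pure, and its $L$-function is meromorphic and satisfies the expected functional equation. In particular, omitting finitely many Euler factors does not affect statements about points to the right of the centre.

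\begin{lemma}\label{lem:potential}
Let finitely many good systems over $F_0$ be given, together with a finite totally real Galois extension $F_1/F_0$. There is a totally real Galois extension $F/F_0$ containing $F_1$, and linearly disjoint over $F_1$ from any prescribed finite extension, with the following property. Over every intermediate field $F'$ with $\Gal(F/F')$ solvable, each of the systems is attached to an isobaric sum of regular cuspidal representations of even rank, with the same weight and exponents.
\end{lemma}

\begin{proof}
For $F'=F$ this is \cite[Thms.\,A and 2.1]{PT}. The construction there provides, for each system, a prime $\lambda$ at which the summands attached to the cuspidal constituents are irreducible. They are pairwise non-isomorphic by regularity.

Now descend from $F$ to $F'$ through cyclic steps of prime degree. At each step, an irreducible $\lambda$-adic summand over the smaller field either remains irreducible over the larger field or is induced from it. In the first case it is cuspidal automorphic by solvable descent \cite[Prop.\,6.5.13]{ACC}, and in the second by cyclic automorphic induction \cite{AC}. The ranks are even because the exponents of each constituent are symmetric and nonzero.
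\end{proof}

\subsection{Two applications of Brauer's theorem}

\begin{prop}\label{prop:cross-galois}
Let $X,X',Y,Y'$ be good systems over $F_0$, and let $m$ be an integer, satisfying the conditions of Thm.\,\ref{thm:cross}(1). Then the four values $L^S(m,X\otimes Y),\dots,L^S(m,X'\otimes Y')$ are finite and nonzero, and their cross ratio $R$ is algebraic. If $F_0=\Q$, then $R$ is equivariant under all of $\Aut(\C)$.
\end{prop}

\begin{proof}
Take $F$ as in Lem.\,\ref{lem:potential}, with $F_1=F_0$. By Brauer's theorem $1=\sum_jc_j\Ind_{F_j}^{F_0}\chi_j$, where $c_j\in\Z$ and $\chi_j$ is a character of the solvable group $\Gal(F/F_j)$. Hence
$$
L^S(s,X\otimes Y)=\prod_jL^S\big(s,(X_{F_j}\otimes\chi_j)\times Y_{F_j}\big)^{c_j}.
$$
The same formula holds for the other three pairs, and also after conjugating all the data, including the $\chi_j$. So $R$ is a product of powers of cross ratios to which Thm.\,\ref{thm:cross}(1) applies. It is therefore algebraic and equivariant under $\Aut(\C/\tilde F)$.

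Let $F_0=\Q$, and write $R^\tau$ for the cross ratio of the $\tau$-conjugate systems. The elements $\sigma$ with $\sigma(R^\tau)=R^{\sigma\tau}$ for all $\tau\in\Aut(\C)$ form a subgroup. We have just seen that it contains $\Aut(\C/F)$. It also contains $\Aut(\C/F^*)$ for a second choice $F^*$ with $F^*\cap F=\Q$. These two groups generate $\Aut(\C)$.
\end{proof}

\begin{prop}\label{prop:artin}
Let $X$ be a spaced good system over $F_0$ whose exponents have absolute value at least $2$, and let $m$ be a critical point to the right of the centre. For every Artin representation $\rho$ of the Galois group of a totally real extension of $F_0$ we have
$$
L^S(m,X\otimes\rho)\ \sim\ L^S(m,X)^{\dim\rho}.
$$
In particular $L(m,X_{F'})\sim L(m,X)^{[F':F_0]}$ for every finite totally real extension $F'/F_0$.
\end{prop}

\begin{proof}
Take $F$ as in Lem.\,\ref{lem:potential}, large enough that $\rho$ factors through $\Gal(F/F_0)$. Let $\Gal(F/F')$ be solvable, and let $\chi$ be a character of this group. Choose a sum $X'$ of representations induced from Hecke characters of $F'K$ that has the same type as $X_{F'}$. By \eqref{eqn:cm}, $L^S(m,X'\otimes\chi)\sim L^S(m,X')$. Thus Thm.\,\ref{thm:cross}(2) gives
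$$
L^S(m,X_{F'}\otimes\chi)\sim L^S(m,X_{F'}).
$$
Climbing a cyclic tower from $F'$ to $F$, we get $L^S(m,X_F)\sim L^S(m,X_{F'})^{[F:F']}$. Now write $\rho=\sum_jc_j\Ind_{F_j}^{F_0}\chi_j$ by Brauer's theorem. Then
$$
L^S(m,X\otimes\rho)^{[F:F_0]}\ \sim\ L^S(m,X_F)^{\sum_jc_j[F_j:F_0]}\ =\ L^S(m,X_F)^{\dim\rho}.
$$
Comparison with the case $\rho=1$ gives the first assertion. For the second, take $\rho=\Ind_{F'}^{F_0}1$.
\end{proof}

\subsection{Exchanging the factors of a tensor product}

\begin{prop}\label{prop:exchange}
Let $M_1,\dots,M_r$, with $r\geq2$, be good systems of rank two over $F_0$ with exponents $\pm\kappa_{i,v}/2$. Assume that $(\kappa_{i,v})_i$ is generic for every real place $v$. Let $N_i$ be a good system of the same type as $M_i$. Put $M=\otimes_iM_i$ and $N=\otimes_iN_i$, and let $N^{(i)}=M_i\otimes\bigotimes_{j\neq i}N_j$. If $m$ is critical and to the right of the centre, then
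$$
\frac{L(m,M)}{L(m,N)}\ \prod_{i=1}^r\frac{L(m,N)}{L(m,N^{(i)})}
$$
is a nonzero algebraic number. It is $\Aut(\C)$-equivariant if $F_0=\Q$.
\end{prop}

\begin{proof}
For each $i$ take
$$
X=M_i,\quad X'=N_i,\quad Y=\bigotimes_{j<i}M_j\otimes\bigotimes_{j>i}N_j,\quad Y'=\bigotimes_{j\neq i}N_j .
$$
The first inequality in \eqref{eqn:generic} says that these are spaced, and the second says that $\delta\geq2$. So Prop.\,\ref{prop:cross-galois} applies. The product of the $r$ cross ratios telescopes to the stated expression.
\end{proof}

\section{\bf $L$-functions}

\subsection{Quadratic periods of Hilbert modular forms}\label{sec:Q}
The weights of a Hilbert newform are always assumed to have the same parity. If $f$ has all weights at least $3$, then it has a quadratic period $Q_v(f)\in\C^\times/\bar\Q^\times$ at each real place $v$. When $f$ transfers to a Shimura curve attached to $v$, this is the Petersson norm of an arithmetic form on that curve, times a power of $\pi$ depending only on the weight. We fix that power by \eqref{eqn:Qcm} below. For $F=\Q$ it gives $\pi^k\langle f,f\rangle$, with the Petersson product divided by the volume.

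We need three properties, which are due to Shimura \cite[\S\,5]{Sh83}, Harris \cite{Ha} and Yoshida \cite{Yo94}, \cite{Yo95}. First, $Q_v(f)$ is unchanged by twists of finite order. Second, if $\theta$ is induced from a Hecke character of $FK$ with positive exponents $y$, then
\begin{equation}\label{eqn:Qcm}
Q_v(\theta)\ \sim\ P_v(y)^2 .
\end{equation}
Third, let $f$ and $f'$ have the same weight $k$, and let $g$ have weight $l$, where $k_v$, $l_v$ and $|k_v-l_v|$ are all at least $4$. Then at a critical point $s\geq1$,
\begin{equation}\label{eqn:Qrs}
\frac{L^u(s,f\times g)}{L^u(s,f'\times g)}\ \sim\ \prod_{v\,:\,k_v>l_v}\frac{Q_v(f)}{Q_v(f')}.
\end{equation}

\subsection{Asai $L$-functions and their critical points}
Let $f$ be a Hilbert newform over $F$ of weight $(k_\tau)_{\tau\in\Sigma}$, where $\Sigma=\Hom(F,\bar\Q)$, and put $\kappa_\tau=k_\tau-1$. The induction to $\Q$ of the compatible system $\rho_f$ is a sum $\bigoplus_{\tau\in\Sigma}\rho_\tau$ of planes permuted by $\Gal(\bar\Q/\Q)$.

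Let $I\subset\Sigma$ have $r\geq2$ elements. Let $\cO$ be its Galois orbit, and let $F_I$ be the totally real field fixed by its stabilizer, so that $[F_I:\Q]=\#\cO$. Then
$$
\As_I(f)=\bigotimes_{\tau\in I}\rho_\tau
$$
is a pure weakly compatible system of rank $2^r$ over $F_I$. For $I=\Sigma$ it is the Asai representation $\As(f)$. In general it is the representation associated with $f$ and the Shimura variety of a quaternion algebra split exactly at the real places in $I$.

The real places of $F_I$ correspond to the sets $J\in\cO$, and the exponents at $J$ are the numbers $\frac12\sum_{\tau\in J}\pm\kappa_\tau$. Let $\delta$ be the least absolute value of an exponent, and suppose that $\delta>0$. The archimedean factor of $L^u(s,\As_I(f))$ is the product of $\Gamma_\C(s+x)$ over the positive exponents. So the critical points are the $s\in\delta+\Z$ with $1-\delta\leq s\leq\delta$.

\subsection{The main results on special values}

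\begin{thm}\label{thm:asai}
Assume that $(\kappa_\tau)_{\tau\in J}$ is generic for every $J\in\cO$. Let $s\neq1/2$ be a critical point. Then $L^u(s,\As_I(f))$ is finite and nonzero, and
$$
L^u(s,\As_I(f))\ \sim\ \prod_{J\in\cO}\Big(\pi^{2^{r-1}s}\prod_{\tau\in J}Q_\tau(f)^{e(\tau,J)}\Big).
$$
\end{thm}

\begin{thm}\label{thm:blasius}
Let $f_1,\dots,f_r$, with $r\geq2$, be elliptic newforms of arbitrary levels and characters, whose weights $k_i$ are such that $(k_i-1)_i$ is generic. Let $M=M(f_1)\otimes\dots\otimes M(f_r)$, with coefficients in the field $E$ generated by the Hecke eigenvalues. Let $m$ be a critical integer other than the centre. Then $L(s,M)$ is finite and nonzero at $m$, and Deligne's conjecture holds:
$$
L(m,M)\ \in\ E^\times\cdot c^+(M(m))\ \subset\ (E\otimes\C)^\times .
$$
\end{thm}

The expression of $c^+(M(m))$ by Petersson norms, Gauss sums and powers of $2\pi i$ is given in \cite{Bl87}; see also \cite[Conj.\,B]{Ch}.

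\subsection{Proof of Thm.\,\ref{thm:asai}}
We assume $s\geq1$ until \S\,\ref{sec:left}.

\subsubsection{\bf Splitting the tensor induction}
The tensor product of the alternating forms on the $\rho_\tau$ is a form of sign $(-1)^r$, which $\Gal(\bar\Q/F_I)$ preserves up to a scalar. A complex conjugation fixes each $\tau$ and has determinant $-1$ on each $\rho_\tau$, so its multiplier is $(-1)^r$. By genericity, $\As_I(f)$ is therefore a spaced good system with $\delta\geq2$.

By \cite[Thm.\,2.1]{PT} there is a totally real Galois extension $F'/\Q$ containing $\tilde F$ over which every $\rho_\tau$ is the system of a Hilbert newform $f_\tau$. We index the real places of $F'$ by $\gamma\in\Gal(F'/\Q)$. The weight of $f_\tau$ at $\gamma$ is then $k_{\gamma\tau}$. By Prop.\,\ref{prop:artin},
\begin{equation}\label{eqn:split}
L^u(s,\As_I(f))^{[F':F_I]}\ \sim\ L^u\Big(s,\bigotimes_{\tau\in I}f_\tau\Big).
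\end{equation}

Choose a Hecke character $\eta$ of $FK$ with exponents $y=(\kappa_\tau/2)_\tau$, such that the induced form $\theta$ has the same type as $f$. Let $\eta_\tau$, $y^\tau$ and $\theta_\tau$ be the pull-backs along $\tau:F\to F'$. Put
$$
q_\tau=Q_\tau(f)/Q_\tau(\theta),\qquad q_{\gamma,\tau}=Q_\gamma(f_\tau)/Q_\gamma(\theta_\tau).
$$

\subsubsection{\bf Base change for the quadratic periods}

\begin{lemma}\label{lem:q}
If $\kappa_{\gamma\tau}\geq7$, then $q_{\gamma,\tau}\sim q_{\gamma\tau}$.
\end{lemma}

\begin{proof}
Regard $F'$ as a Galois extension of $F$ by means of $\tau$, and put $v=\gamma\tau$. Take a CM form $g$ over $F$ of weight $4$ at $v$ and of very large even weight at the other places. The systems $\rho_f\otimes\rho_g$ and $\rho_\theta\otimes\rho_g$ satisfy the hypotheses of Prop.\,\ref{prop:artin}. Combining that proposition with \eqref{eqn:Qrs} over $F$ and over $F'$, we obtain
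$$
\prod_{\gamma'\,:\,\gamma'\tau=v}q_{\gamma',\tau}\ \sim\ q_v^{[F':F]}.
$$
By \eqref{eqn:Qrs} again, a single factor $q_{\gamma',\tau}$ is a ratio of critical values of $f_\tau\times g'$ and $\theta_\tau\times g'$. Here $g'$ is a CM form over $F'$ of weight $4$ at $\gamma'$ and of large weight elsewhere. The group $\Gal(F'/F)$ fixes $f_\tau$ and $\theta_\tau$, preserves $L$-functions, and permutes the places $\gamma'$ above $v$ transitively. Hence the $[F':F]$ factors are all equal in $\C^\times/\bar\Q^\times$, and the lemma follows.
\end{proof}

The lemma covers every period that we need. Indeed, suppose $e(\tau,J)>0$. Then some signed sum over $J\setminus\{\tau\}$ has absolute value $c<\kappa_\tau$. Genericity gives $c\geq3$ and $\kappa_\tau-c\geq4$, so $\kappa_\tau\geq7$.

\subsubsection{\bf Comparison with the CM form}
For $\tau\in I$, the system $\bigotimes_{\tau'\neq\tau}\theta_{\tau'}$ is a sum of CM forms $g_\epsilon$, indexed by $\epsilon\in\{\pm1\}^{I\setminus\{\tau\}}$ modulo an overall sign. The weight of $g_\epsilon$ at $\gamma$ is $1+|\sum_{\tau'\neq\tau}\epsilon_{\tau'}\kappa_{\gamma\tau'}|$. By genericity, \eqref{eqn:Qrs} applies to $f_\tau$, $\theta_\tau$ and $g_\epsilon$. By \eqref{eqn:e}, exactly $e(\gamma\tau,\gamma I)$ of the $g_\epsilon$ have smaller weight than $f_\tau$ at $\gamma$. Thus Prop.\,\ref{prop:exchange} over $F'$ and Lem.\,\ref{lem:q} give
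\begin{equation}\label{eqn:ratio}
\frac{L^u(s,\bigotimes_\tau f_\tau)}{L^u(s,\bigotimes_\tau\theta_\tau)}
\ \sim\ \prod_{\tau\in I}\prod_\epsilon\frac{L^u(s,f_\tau\times g_\epsilon)}{L^u(s,\theta_\tau\times g_\epsilon)}
\ \sim\ \prod_\gamma\prod_{\tau\in I}q_{\gamma\tau}^{\,e(\gamma\tau,\gamma I)} .
\end{equation}

The denominator on the left is a product of $2^{r-1}$ Hecke $L$-values of $F'K$. Their exponents are $\sum_\tau\epsilon_\tau y^\tau$, with $\epsilon\in\{\pm1\}^I$ modulo an overall sign. Apply \eqref{eqn:cm} to each. The period $P_\gamma(y^\tau)\sim P_{\gamma\tau}(y)$ then appears with the exponent
$$
\frac12\sum_{\epsilon\in\{\pm1\}^I}\epsilon_\tau\,{\rm sgn}\Big(\sum_{\tau'\in I}\epsilon_{\tau'}\kappa_{\gamma\tau'}\Big)\ =\ 2\,e(\gamma\tau,\gamma I),
$$
as one sees by summing first over $\epsilon_\tau$. By \eqref{eqn:Qcm},
\begin{equation}\label{eqn:allcm}
L^u\Big(s,\bigotimes_{\tau \in I}\theta_\tau\Big)\ \sim\ \prod_\gamma\Big(\pi^{2^{r-1}s}\prod_{\tau\in I}Q_{\gamma\tau}(\theta)^{e(\gamma\tau,\gamma I)}\Big).
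\end{equation}
As $\gamma$ runs through $\Gal(F'/\Q)$, the set $\gamma I$ runs $[F':F_I]$ times through $\cO$. So \eqref{eqn:split}, \eqref{eqn:ratio} and \eqref{eqn:allcm} give the $[F':F_I]$-th power of the asserted relation, and hence the relation itself.

\subsubsection{\bf The points to the left of the centre}\label{sec:left}
In the unitary normalization, the dual of $\As_I(f)$ is $\As_I(\bar f)$, and $\bar f$ is a twist of $f$ by a character of finite order. The $\varepsilon$-factor in the functional equation is algebraic at the critical points. Put $c=2^{r-1}\#\cO$. The archimedean factor at $s$ divided by the one at $1-s$ is an algebraic multiple of $\pi^{c(1-2s)}$. Therefore
$$
L^u(1-s,\As_I(f))\ \sim\ \pi^{c(1-2s)}\,L^u(s,\As_I(\bar f)),
$$
and the formula at $1-s$ follows from the formula for $\bar f$ at $s$. \qed

\subsection{Proof of Thm.\,\ref{thm:blasius}}
The determinant of $M$ is a Tate twist of a Dirichlet motive, and the functional equation holds by \cite[Cor.\,2.2]{PT}. So by \cite[Thm.\,5.6]{De} we may assume that $m$ lies to the right of the centre. We may also enlarge $E$.

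Let $\eta_i$ be a Hecke character of $K$ of infinity type $(k_i-1,0)$, with motive $M(\eta_i)$; see \cite{Sc}. Put $M_i=M(f_i)$ and $N_i=\Res_{K/\Q}M(\eta_i)$, and form $N$ and $N^{(i)}$ as in Prop.\,\ref{prop:exchange}.

\subsubsection{\bf The periods}
Consider any tensor product of rank two motives with the given Hodge types. Its period $c^\pm$ is a polynomial over $\Q$ in the entries of the $2\times2$ period matrices of the factors, and this polynomial depends only on the weights. In each factor it is semi-invariant under the torus that preserves the eigenspaces of complex conjugation and under the Borel subgroup that preserves the Hodge filtration. Hence it is a rational multiple of a monomial in the periods $c^+$, $c^-$ and the determinant periods of the factors; see \cite{Bl87}, \cite{Yo01}. It follows that
$$
\frac{c^+(M(m))}{c^+(N(m))}\ \prod_{i=1}^r\frac{c^+(N(m))}{c^+(N^{(i)}(m))}\ \in\ E^\times .
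$$
By Prop.\,\ref{prop:exchange}, the same expression in the $L$-values lies in $E^\times$. It therefore suffices to prove Deligne's conjecture for $N$ and the $N^{(i)}$.

\subsubsection{\bf The remaining cases}
The motive $N$ is a sum of motives $\Res_{K/\Q}M(\eta)$, and for these the conjecture is known \cite{Bl86}. The motive $N^{(i)}$ is a sum of motives $M(f_i)\otimes\Res_{K/\Q}M(\eta)$, where the theta series $\theta_\eta$ has weight at least $4$ and different from $k_i$. For $M(f_i)\otimes M(\theta_\eta)$ the conjecture is Shimura's theorem \cite{Sh76}, \cite{Sh77}.

By the monomial formula above, it remains to check that $M(\theta_\eta)$ and $\Res_{K/\Q}M(\eta)$ have the same periods $c^\pm$ and the same determinant period. Their determinants are the same Tate twist of a Dirichlet motive. Their periods $c^\pm$ agree because Deligne's conjecture holds for the Dirichlet twists of both (\cite[\S\,7]{De}, \cite{Bl86}), and their common twisted $L$-functions are nonzero at the last critical point. \qed

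\subsection{An example}
Let $F$ be any totally real quartic field, and let $f$ be a Hilbert newform over $F$ of weight $(13,21,25,29)$ and of any level. The family $\kappa=4\cdot(3,5,6,7)$ is generic, with $\delta=2$, and the numbers $e(\tau,\Sigma)$ are $0,2,2,2$. The Asai $L$-function has degree $16$ and critical points $-1,0,1,2$. At all four of them,
$$
L^u(s,\As(f))\ \sim\ \pi^{8s}\,\big(Q_{\tau_2}(f)\,Q_{\tau_3}(f)\,Q_{\tau_4}(f)\big)^2 .
$$
More generally, if $r$ is even, or if the weights are odd, then $1/2$ is not critical, and Thm.\,\ref{thm:asai} accounts for every critical value.

\end{document}
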